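\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\sep}{\operatorname{sep}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Controllability of the Schrödinger equation in polygons\\ from arbitrary open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in every polygon the Schrödinger equation can be steered between any two analytic states, in any time, by a control acting on an arbitrary open subset of the polygon or of its boundary. In rational polygons the same holds for Gevrey states of order less than $4/3$. In almost every convex polygon it holds, with internal control, for Gevrey states of some order larger than~$1$. In particular, the eigenfunctions of a polygon are never exponentially small on an open set, unlike those of the disc.
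\end{abstract}

\section{Introduction}

When the control region is large, exact controllability of the Schrödinger equation follows from multiplier identities~\cite{Mac} or from the geometric control condition~\cite{Leb}. On an interval, Martin, Rosier and Rouchon~\cite{MRR} obtain it by flatness: they express the solution through the time derivatives of a boundary trace, and so bring Gevrey states to rest in any time. In higher dimension, arbitrarily small regions are known to suffice in only a few geometries, such as rectangles and tori~\cite{Har,Jaf,AM}, the equilateral triangle~\cite{AL}, and negatively curved surfaces~\cite{DJN}. In a general smooth domain, quantitative unique continuation~\cite{LL} gives a cost $e^{Ck}$ at frequency~$k$, and the disc shows that this is optimal. For general polygons and polyhedra, the estimates of~\cite{HHM,CGM,QD} require a neighbourhood of all the corners. In rational polygons, a density-one sequence of eigenfunctions equidistributes~\cite{MR}. To our knowledge, no bound better than $e^{Ck}$ that holds for all solutions and all open sets has been proved in any non-integrable plane domain.

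We consider a polygon $P$ and the two control systems
\begin{align}
i\psi_t+\Delta\psi&=\mathbf 1_\omega h\ \text{ in }(0,T)\times P, & \psi&=0\ \text{ on }(0,T)\times\partial P,\label{int}\\
i\psi_t+\Delta\psi&=0\ \text{ in }(0,T)\times P, & \psi&=\mathbf 1_\Gamma h\ \text{ on }(0,T)\times\partial P,\label{bdy}
\end{align}
where $\omega\subset P$ and $\Gamma\subset\partial P$ are nonempty and open. Theorem~\ref{main} shows that, for every $T>0$, the cost at frequency $k$ is $e^{o(k)}$ in \emph{every} polygon. It is at most $\exp(k^{3/4+o(1)})$ in rational polygons. For~\eqref{int} in almost every convex polygon, it is at most $\exp(k^\gamma)$ with $\gamma<1$. Hence all analytic states, respectively all Gevrey states of a suitable order, can be controlled. Some regularity of the states is needed in this generality. System~\eqref{bdy} is not exactly controllable in its energy space from one side of a rectangle~\cite{RTTT}, and the superscars of Bogomolny and Schmit~\cite{BS} point to a similar failure for~\eqref{int}.

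The proof has two steps. We first show that a solution which is very small on the control region is not diffracted by the vertices: near each of them it is a smooth solution in the plane, up to a very small error. As in the flatness approach, we carry all the time derivatives together, so that $\partial_t$ becomes a parameter in a stationary equation. The tools are the holomorphy of the diffracted wave and a counting argument on billiard rays. We then show that no such solution exists. Its space derivatives would again be solutions and would span a large space, whereas an energy inequality for the geodesic flow bounds the dimension of that space. No transitivity or ergodicity of irrational billiards is used.

Section~\ref{sec:pre} contains the definitions and two lemmas on the geodesic flow. Sections~\ref{sec:vert} and~\ref{sec:transp} carry out the two steps. The main theorem is stated and proved in Section~\ref{sec:control}.

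\section{Preliminaries}\label{sec:pre}

A \emph{polygon} is a bounded connected open set $P\subset\R^2$ bounded by finitely many disjoint simple closed broken lines. Let $A$ be the operator $-\Delta$ on $P$ with Dirichlet conditions. The states of \emph{Gevrey order} $s\ge1$ form the space
\[
\cG^s:=\bigcup_{\varepsilon>0}D\bigl(\exp(\varepsilon A^{1/(2s)})\bigr).
\]
Thus $\cG^1$ is the space of analytic vectors of $A$. For $s>1$, $\cG^s$ contains every Gevrey function of order $s$ with compact support in $P$.

Shrinking $\Gamma$, we assume that its closure contains no vertex. We put $\cC u:=u|_\omega$ for~\eqref{int}, $\cC u:=\partial_nu|_\Gamma$ for~\eqref{bdy}, and
\[
O_T(u_0):=\Bigl(\int_0^T\|\cC e^{-itA}u_0\|^2dt\Bigr)^{1/2}.
\]
Unlabelled norms of functions are $L^2$ norms. Elliptic regularity gives $\|\cC u\|+\|u\|_\infty\le C\|Au\|$. Solutions of~\eqref{bdy} are defined by transposition.

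Let $G\subset O(2)$ be generated by the linear parts of the reflections in the sides of $P$. For $n\ge2$, let $\sep(n)>0$ be the smallest angle of a nontrivial rotation that is a product of at most $n$ of these generators. The polygon is \emph{rational} if $G$ is finite, and \emph{Diophantine of exponent} $\tau$ if $\sep(n)\ge cn^{-\tau}$. By the Borel--Cantelli lemma, almost every $N$-gon is Diophantine of every exponent $\tau>N-1$.

A vertex is \emph{illuminated} if some billiard trajectory issued from it enters $\omega$, or hits $\Gamma$ transversally, before meeting a vertex. All vertices are illuminated when $P$ is convex and the control is internal. They are also all illuminated when $P$ is rational, since the flow on the unfolded surface is then minimal in all but countably many directions~\cite{MT}. We treat three cases:
\begin{enumerate}[(a)]
\item $P$ is any polygon and $s=1$;
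\item $P$ is rational and $1\le s<\frac43$;
\item $P$ is Diophantine of exponent $\tau$, its vertices are illuminated, and $1\le s<1+\frac1{8+8\tau}$.
\end{enumerate}

We use two flat surfaces. The \emph{double} $X$ consists of two copies of $\overline P$ glued along $\partial P$. A vertex of angle $\beta$ becomes a cone point of angle $2\beta$, and functions on $P$ are extended to odd functions on $X$. The \emph{unfolding} $Y$ consists of the tiles $\overline P\times\{g\}$, $g\in G$, where $(z,g)$ is glued to $(z,gg')$ if $z$ lies on a side with reflection $g'$. The vertices with $\beta/\pi\notin\mathbb Q$ are removed from $Y$. The surface $Y$ is a branched cover of $X$ minus these vertices. Its coordinates $gz$ are defined up to translation, so directions and partial derivatives make sense globally on~$Y$. On both surfaces $\Delta$ is the Friedrichs Laplacian.

The bundle $SX$ of unit vectors at regular points of $X$ has finite volume. We regard functions on $SX$ as functions of $(z,\xi)\in SY=Y\times S^1$, and $\nabla$ is the gradient in $z$. We fix a closed segment $\sigma\subset X$ inside the control region, and write $\sigma$ also for its preimage in $Y$.

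The following lemma rests on the Fourier decomposition of Guillemin and Kazhdan~\cite{GK}, which is used on flat cone surfaces in~\cite{FM}.

\begin{lem}\label{pestov}
Let $Z$ be $X$ or $Y$. There is a constant $C$, depending only on $P$ and $\sigma$, with the following properties.
\begin{enumerate}[(i)]
\item If $f$ is Lipschitz on $Z$, has compact support and vanishes on $\sigma$, then $\|f\|\le C\|\nabla f\|$.
\item Let $F\ge0$ be bounded and measurable on $SZ$, and uniformly Lipschitz in $z$. If $F$ vanishes over $\sigma$ and outside a compact set of area $\cA$, then
\[
\Bigl(\int_{SZ}F\Bigr)^2\le C\cA\,\|\xi\cdot\nabla F\|\,\|\nabla F\|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
On $X$, (i) is the Poincaré inequality. On $Y$, apply that inequality to the function $(\sum|f|^2)^{1/2}$ on $X$, where the sum runs over the fibre.

For (ii), write $\xi=e^{i\theta}$ and $F=\sum F_n(z)e^{in\theta}$ in a chart. A change of chart multiplies $F_n$ by a constant of modulus one. Hence $F_n\,d\overline{F_n}$ is a bounded global form, and Stokes' formula gives $\|\partial F_n\|=\|\bar\partial F_n\|=:a_n$. Since $\xi\cdot\nabla=e^{i\theta}\partial+e^{-i\theta}\bar\partial$, we have $(\xi\cdot\nabla F)_{n+1}=\partial F_n+\bar\partial F_{n+2}$. Moreover $\sum a_n^2\le C\|\nabla F\|^2$. Therefore
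\[
a_0^2=\sum_{j\ge0}(a_{2j}^2-a_{2j+2}^2)\le\sum_{j\ge0}\|(\xi\cdot\nabla F)_{2j+1}\|\,(a_{2j}+a_{2j+2})\le C\|\xi\cdot\nabla F\|\,\|\nabla F\|.
\]
Finally $(\int F)^2\le C\cA\|F_0\|^2\le C\cA a_0^2$ by (i).
\end{proof}

Near a vertex of $X$ we use polar coordinates $(r,\theta)$, with $\theta\in\R/2\beta\Z$. The half-line of angle $\theta$ carries an \emph{outgoing} ray and an \emph{incoming} ray. The next lemma replaces the classical minimality argument for rational billiards~\cite{MT}, and is valid in every polygon.

\begin{lem}\label{pair}
Let $\cD\subset SX$ be open and invariant along the geodesic segments that avoid the vertices. If $\cD$ contains a ray at the vertex $p$, then for some $\theta$ it contains both the outgoing ray of angle $\theta$ and the incoming ray of angle $\theta+\pi$ at $p$.
\end{lem}

\begin{proof}
Reversing the flow and the orientation if necessary, we may assume that $\cD$ contains the incoming rays of angle $\theta+\pi$ for all $\theta$ in a compact interval $I$ of positive length. Suppose that none of the outgoing rays $\ell_\theta$, $\theta\in I$, lies in $\cD$. We discard the countably many $\ell_\theta$ that end at a vertex.

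Use Cartesian coordinates in which $\ell_\theta$ is the positive $x$-axis and $y>0$ is its left side. Since $\cD$ is open, there is $y_0>0$ such that, for all $\theta\in I$, the horizontal rays passing $p$ at heights $0<y<y_0$ lie in $\cD$. Call $(x,y)\in(0,\infty)\times(0,y_0)$ a \emph{record} of $\theta$ if the rectangle $(0,x]\times[0,y]$ is immersed in $X$ with its corner $(x,y)$, and no other point, sent to a vertex.

Let $\Theta$ be the union of the circles of directions at the vertices. To a record we associate the element $\theta'\in\Theta$ that points down from $(x,y)$. This element determines $\theta$ and the record. Indeed, move from the vertex in the direction $\theta'$, carrying the horizontal unit vector. This vector first leaves $\cD$ at $(x,0)$, and following it backward to the first vertex recovers $x$ and $\theta$.

The diagonal of a record rectangle is one of the countably many segments that join two vertices. For a given segment, the map $\theta\mapsto\theta'$ is an isometry. By the injectivity just proved,
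\[
\int_I\#\{\text{records of }\theta\}\,d\theta\le|\Theta|<\infty .
\]
So almost every $\theta\in I$ has finitely many records. There is then a half-strip $(0,\infty)\times(0,y_\theta)$ free of vertices, with $0<y_\theta<y_0$. Its horizontal vectors lie in $\cD$. The map sending $(\theta,x,y)$ to the corresponding vector has Jacobian one, and it is injective by the same reconstruction. This contradicts the finiteness of the volume of $SX$.
\end{proof}

Let $\rho>0$ be small. A function $w$ on $Y$, smooth away from the vertices, is called \emph{$\rho$-transparent} if
\begin{itemize}
\item it vanishes within distance $10\rho$ of $\sigma$ and of the removed vertices;
\item within distance $10\rho$ of any other vertex $p$, it is a smooth function of the plane vector $z-p$.
\end{itemize}
A function on $X$ is $\rho$-transparent if its lift is. The derivatives of a $\rho$-transparent function on $Y$ are $\rho$-transparent, and integration by parts produces no terms at the vertices. The translate $w(z+a)$ is unambiguous for $|a|\le2\rho$.

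If $w$ has compact support in $X$ or in $Y$, and $b$ is a radial kernel supported in $|a|\le2\rho$, then
\begin{equation}\label{radial}
\int b(a)\,w(\cdot+a)\,da=\hat b(\sqrt{-\Delta})\,w,
\end{equation}
as in the plane. Indeed, the circular means $M(r)$ of $w$ lie in the domain of $\Delta$ and satisfy $M''+M'/r=\Delta M$ with $M(0)=w$. Hence $M(r)=J_0(r\sqrt{-\Delta})w$.

\section{Transparency of the vertices}\label{sec:vert}

In this section and the next we are in one of the cases (a), (b), (c). We consider a sequence $k\to\infty$ and solutions $u(t)=e^{-itA}u_0$, depending on $k$, such that
\begin{equation}\label{hyp}
u_0=\mathbf 1_{[k^2-k,\,k^2+k]}(A)u_0,\qquad\|u_0\|=1,\qquad O_T(u_0)\le e^{-cK},\qquad K:=k^{1/s}.
\end{equation}
The positive constants $c,C$ never depend on $k$, and all statements are for $k$ large. We put $J:=[T/4,3T/4]$. A quantity is \emph{negligible} if it is $O(e^{-cK})$ for some $c>0$, uniformly for $t\in J$.

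Let $B:=(A-k^2)/k$, and collect the time derivatives of $u$ in the $\ell^2$-valued function
\[
U:=(2^{-j}B^ju)_{j\ge0}.
\]
Then $|U|\le k^C$. If $S$ is the shift $(x_j)\mapsto(2x_{j+1})$ on $\ell^2$, we have at each time
\begin{equation}\label{helm}
\Delta U+\kappa^2U=0,\qquad\kappa:=(k^2+kS)^{1/2},\qquad\|\kappa-k\|\le2 .
\end{equation}

Let $\phi_{z,\xi}(a):=e^{ik\xi\cdot(a-z)-k|a-z|^2}$. We call $(z_0,\xi_0)\in SX$ \emph{dark} if $\int\chi U\,\overline{\phi_{z,\xi}}$ is negligible, uniformly for $(z,\xi)$ near $(z_0,\xi_0)$ in $\R^2\times\R^2$. Here $\chi$ is a cutoff in a chart, equal to $1$ near $z_0$. The other points of $SX$ are \emph{bright}.

A \emph{packet} at $(z_0,\xi_0)$ is a function $\Phi$, possibly operator-valued, which is holomorphic in a fixed complex ball around $z_0$ and satisfies there
\[
|e^{-ik\xi_0\cdot z}\Phi(z)|\le k^C\exp\bigl(-ck|\Re z-z_0|^2+Ck|\Im z|^2\bigr).
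\]
The integral of $\Phi^*U$ over the real ball is negligible if $(z_0,\xi_0)$ is dark, locally uniformly in $(z_0,\xi_0)$. This is the usual property of the FBI transform~\cite[Chapter~3]{Mar}. One applies Parseval's formula for the family $\phi_{z,\xi}$. The transform of $U$ is negligible near $(z_0,\xi_0)$, and a shift of contour shows that the transform of $\Phi$ is $O(e^{-ck})$ elsewhere.

\begin{lem}\label{dark}
The function $U$ is negligible within distance $cK/k$ of $\sigma$. The dark set is open and invariant along the geodesic segments that avoid the vertices. It contains all vectors over $\omega$, respectively all vectors over $\Gamma$ that are transversal to~$\Gamma$.
\end{lem}

\begin{proof}
The function $y(t):=e^{ik^2t}\cC u(t)$ is entire of exponential type at most $k$, and $\|y\|+\|y'\|\le k^C$ on $\R$. By~\eqref{hyp} it is therefore $O(e^{-cK})$ at each point of $[0,T]$. The two-constants theorem gives $\|y(t)\|\le e^{k|\Im t|-cK}$ in a fixed complex neighbourhood of $J$. Cauchy's formula on circles of radius $j/k$ then yields $\|\cC B^ju(t)\|\le C\sqrt j\,e^{-cK}$ for $t\in J$ and $1\le j\le ck$. For larger $j$ the factor $2^{-j}$ is negligible. So $\cC U$ is negligible, and so are the Cauchy data of $U$ on a segment slightly longer than $\sigma$.

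By~\eqref{helm}, $e^{x_0\kappa}U(z)$ is harmonic in $(x_0,z)\in\R^3$. Apply the Hölder stability of the Cauchy problem for harmonic functions~\cite{ARRV} in balls of radius $r$ centred on $\{0\}\times\sigma$. It bounds $U$ by $k^Ce^{Ckr-cK}$ within distance $r/2$ of $\sigma$. This is negligible when $r$ is a small multiple of $K/k$.

The dark set is open by definition. Develop in the plane a neighbourhood of a regular segment, and let $\chi=1$ near the segment. For $(z,\xi)$ close to a unit vector tangent to it, $\Phi_x:=e^{ix\Delta/(2k)}\phi_{z,\xi}$ is a packet at $(z+x\xi,\xi)$. As long as this point stays near the segment, \eqref{helm} gives
\[
\frac d{dx}\int\chi U\,\overline{\Phi_x}=\frac i2(k+S)\int\chi U\,\overline{\Phi_x}+O(e^{-ck}).
\]
This proves invariance. Vectors over $\omega$ are clearly dark. Near $\Gamma$, replace $U$ by $0$ on one side. The resulting function satisfies~\eqref{helm} up to a negligible source on $\Gamma$, so the same computation shows that transversal vectors are dark.
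\end{proof}

Near a vertex, separation of variables gives
\[
U=\sum_{\nu\in(\pi/\beta)\Z}J_{|\nu|}(\kappa r)\,a_\nu e^{i\nu\theta},\qquad a_\nu\in\ell^2,\quad a_{-\nu}=-a_\nu,
\]
where $\theta$ is measured from a side. We write $U=U^{\rm e}+U^{\rm d}$, where $U^{\rm e}$ collects the terms with $\nu\in\Z$. If $\beta/\pi$ is irrational, then $U^{\rm e}=0$. Otherwise $U^{\rm e}$ is an average of finitely many rotations of $U$, and it is a smooth solution of~\eqref{helm} in a plane disc.

\begin{prop}\label{vertex}
If some ray at the vertex $p$ is dark, then $U^{\rm d}$ is negligible within distance $cK/k$ of $p$.
\end{prop}

\begin{proof}
Fix a small $\delta>0$, and put
\[
b_\nu:=e^{-\nu^2/(\delta k)}a_\nu,\qquad E_\pm(\theta):=\sum_\nu b_\nu e^{\pm i\pi|\nu|/2}e^{i\nu\theta}.
\]
We first show that $|E_\pm|\le k^C$, that $E_+$ is negligible near the angle of a dark incoming ray, and that $E_-$ is negligible near the angle of a dark outgoing ray.

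Sommerfeld's integral~\cite{Wat} reads
\[
h_\nu(x):=\pi e^{i\pi|\nu|/2}H^{(1)}_{|\nu|}(x)=\int e^{ix\cos\alpha+i\nu\alpha}d\alpha .
\]
The contour is given by $\sqrt2\sin(\alpha/2)=e^{-i\pi/4}q$ with $q\in\R$. On it, $\cos\alpha=1+iq^2$ and $|d\alpha/dq|\le\sqrt2$. By Poisson summation,
\begin{align*}
\Psi(r,\theta)&:=\sum_\nu e^{-\nu^2/(\delta k)}e^{i\nu(\theta_0-\theta)}h_\nu(\kappa r)\\
&\phantom{:}=C\sqrt k\sum_{j\in\Z}\int e^{i\kappa r\cos\alpha}\,e^{-\delta k(\theta_0-\theta+\alpha+2\beta j)^2/4}\,d\alpha .
\end{align*}
Fix a small radius $r_0$. If $\delta\ll r_0$, the decay $e^{-kq^2\Re r}$ of the first factor absorbs the growth of the second. For complex $r$ near $r_0$ and $\theta$ near the real axis, we obtain
\[
\|e^{-ikr}\Psi\|\le k^C\exp\bigl(-ck\operatorname{dist}(\Re\theta,\theta_0+2\beta\Z)^2+Ck|\Im\theta|^2\bigr).
\]
The Wronskian of $J_\nu$ and $H^{(1)}_\nu$ gives, for each $r$,
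\[
\int_0^{2\beta}(\partial_r\Psi\,U-\Psi\,\partial_rU)\,r\,d\theta=4i\beta E_+(\theta_0).
\]
Average this identity near $r_0$ with the weight $e^{-k(r-r_0)^2}$ and integrate by parts. Up to $O(e^{-ck})$, we find $E_+(\theta_0)=\int\Phi^*U$, where $\Phi$ is a packet at the incoming vector over $(r_0,\theta_0)$. This proves the claims for $E_+$. The second Hankel function gives those for $E_-$. The bound $|E_+|\le k^C$, with $2\delta$ in place of $\delta$, also shows that
\begin{equation}\label{tail}
|b_\nu|\le k^Ce^{-\nu^2/(2\delta k)} .
\end{equation}

By Lemmas~\ref{pair} and~\ref{dark}, there is an interval $I$ on which both $E_-(\theta)$ and $E_+(\theta+\pi)$ are negligible. In their difference the negative frequencies cancel:
\[
E_+(\theta+\pi)-E_-(\theta)=\sum_{\nu>0}(e^{2\pi i\nu}-1)\,e^{-i\pi\nu/2}\,b_\nu e^{i\nu\theta}.
\]
This is a holomorphic function of $e^{i\pi\theta/\beta}$ in the unit disc. It is bounded by $k^C$ and negligible on an arc. By the two-constants theorem it is negligible on the circle of radius $\frac12$, and so
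\begin{equation}\label{div}
|e^{2\pi i\nu}-1|\,|b_\nu|\le e^{C|\nu|-cK}\qquad\text{for all }\nu .
\end{equation}

We deduce that, for $c_1$ small, the $a_\nu$ with $\nu\notin\Z$ and $|\nu|\le c_1K$ are uniformly negligible. If $n$ is the integer nearest to $|\nu|$, the rotation of angle $2n\beta$ shows that $2\beta\bigl||\nu|-n\bigr|\ge\sep(2n)$. Thus~\eqref{div} suffices in cases (b) and (c). It also suffices in case (a) when $\beta/\pi$ is rational. In the remaining case $K=k$, so~\eqref{tail} and~\eqref{div} show that $E_-(\theta+2\pi)-E_-(\theta)$ is negligible for all $\theta$. Finitely many translates of $I$ by multiples of $2\pi$ cover $\R/2\beta\Z$. Hence $E_-$ is negligible everywhere, and so are all the $b_\nu$. This proves the assertion.

For $\nu\ge0$ and $\Re\zeta>0$, Schläfli's integral~\cite{Wat} gives $|J_\nu(\zeta)|\le2e^{|\Im\zeta|}$. Hence $\|J_{|\nu|}(\kappa r)\|\le C$, and the terms of $U^{\rm d}$ with $|\nu|\le c_1K$ have a negligible sum. Now let $|\nu|>c_1K$ and $r\le r_1:=c_1K/(2k)$. By~\eqref{helm}, $f(r):=|J_{|\nu|}(\kappa r)a_\nu|$ satisfies $f''+f'/r\ge\nu^2f/(4r^2)$ where it is positive. The maximum principle gives $f(r)\le k^C(r/r_1)^{|\nu|/2}$. So these terms have a negligible sum for $r\le r_1/2$.
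\end{proof}

We say that $v$ is a solution \emph{of accuracy} $H$ on a time interval if it is a finite sum $\sum e^{-i\lambda t}v_\lambda$ with $|\lambda-k^2|\le k$ and if, for $|\alpha|\le k$,
\begin{equation}\label{acc}
\begin{aligned}
|\partial_z^\alpha v|&\le k^{C(1+|\alpha|)}&&\text{for all }t\in\R,\\
|\partial_z^\alpha(i\partial_t+\Delta)v|&\le k^{C(1+|\alpha|)}e^{-H}&&\text{on that interval}.
\end{aligned}
\end{equation}

\begin{prop}\label{regular}
For $R:=cK/k$ with $c$ small, there is an $R$-transparent solution $\tilde u$ on $X$, of accuracy $c'K$ on $J$ for some $c'>0$, such that $\tilde u-u$ is negligible.
\end{prop}

\begin{proof}
We claim that every vertex has a dark ray. In cases (b) and (c) the vertices are illuminated, and the claim follows from Lemma~\ref{dark}.

In case (a), where $K=k$, fix a small $\varepsilon>0$ and define on $Y\times S^1$
\[
d(z,\xi):=\min\bigl(\varepsilon,\ \operatorname{dist}(z,\{z':(z',\xi)\text{ is bright}\})\bigr).
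\]
This is a measurable function on $SX$, and it is $1$-Lipschitz in $z$. By Lemma~\ref{dark} it equals $\varepsilon$ over~$\sigma$. We check that $\xi\cdot\nabla d=0$ almost everywhere.
\begin{itemize}
\item In a disc without vertices, the bright set in the direction $\xi$ is a union of chords parallel to $\xi$.
\item Near a vertex that has a dark ray, Proposition~\ref{vertex} shows that the bright set is that of $U^{\rm e}$ in a disc of fixed radius. So it is the preimage of a union of parallel chords of a plane disc, and $d$ can be computed in the plane.
\item Near any other vertex, $z$ lies in a half-disc bounded by two rays parallel to $\xi$, both bright. The distance can be computed in this half-disc.
\end{itemize}
In each case $d$ depends locally only on the coordinate transversal to $\xi$. Lemma~\ref{pestov}(ii), applied to $\varepsilon-d$, now gives $d=\varepsilon$ almost everywhere. But if all rays at $p$ were bright, we would have $d(z,\xi)\le\operatorname{dist}(z,p)$ for all $\xi$. This proves the claim.

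So Proposition~\ref{vertex} applies at every vertex $p$. Let $u^{\rm d}_p$ be the first component of $U^{\rm d}$ at $p$. Choose Gevrey cutoffs $\chi_\sigma$, $\chi_p$ at scale $R$, equal to $1$ within distance $10R$ of $\sigma$, respectively of $p$, and supported within distance $20R$. Put
\[
\tilde u:=u-\chi_\sigma u-\sum_p\chi_pu^{\rm d}_p .
\]
Interior estimates for the harmonic function $e^{x_0\kappa}U$ give $|\partial^\alpha U(z)|\le k^{C|\alpha|}\sup_{|a|\le1/k}|U(z+a)|$ for $|\alpha|\le k$, at distance more than $1/k$ from the vertices. The same holds for $U^{\rm d}$, and for $U^{\rm e}$ up to the vertex. Together with Lemma~\ref{dark} and Proposition~\ref{vertex}, this gives~\eqref{acc}.
\end{proof}

\section{Transparent solutions of the Schrödinger equation}\label{sec:transp}

We first show that a transparent solution with compact support cannot be very accurate. We put $t_0:=T/2$.

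\begin{prop}\label{dim}
Let $v$ be a $\rho$-transparent solution on $Y$, of accuracy $H$ on a fixed interval centred at $t_0$, with $\|v(t_0)\|\ge k^{-C}$. Suppose that the $\rho$-neighbourhood of its support stays in a compact set of area $\cA\le k$. If $\rho\ge k^{-1/3}$ and $k^c\le H\le k$, then
\[
H\le C\cA\rho^{-3}\log k .
\]
\end{prop}

\begin{proof}
We may decrease $\rho$ by a constant factor. Let $N:=-i(\partial_x+i\partial_y)$ and $m:=\lfloor c_2H/\log k\rfloor$, with $c_2$ small. For a polynomial $Q$, let $|Q|_1$ be the sum of the moduli of its coefficients.

\emph{Step 1: a space of solutions of dimension $m+1$.} Let $w=Q(N)v$, with $Q\ne0$ and $\deg Q\le m$, and suppose that
\begin{equation}\label{large}
\|w(t_0)\|\ge k^{-2m}\,|Q|_1\,\|v(t_0)\| .
\end{equation}
Normalize $\|w(t_0)\|=1$. By~\eqref{acc} and the choice of $c_2$, we have $\|w(t)\|\le e^k$ on $\R$ and $\|(i\partial_t+\Delta)w\|\le e^{-H/2}$ on the given interval. In particular $\|w(t)\|=1+o(1)$ on that interval.

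The function $e^{ik^2t}w(t)$ has exponential type at most $k$. Seen from a point within $1/k$ of the middle half of the interval, the complement of the interval has harmonic measure $O(1/k)$. So the function is bounded at such points. Cauchy's formula now gives, on the middle half,
\begin{equation}\label{good}
\|w\|=1+o(1),\qquad\|(i\partial_t+\Delta)w\|\le e^{-H/2},\qquad\|(\Delta+k^2)w\|\le Ck ,
\end{equation}
with $C$ depending only on the interval. Consequently $\|Nw\|=\|\nabla w\|\le2k$.

Let $\zeta=\zeta_1+i\zeta_2\in\mathbb C$. Integration by parts and Lemma~\ref{pestov}(i) give
\[
\|(N-\zeta)w\|=\|(\nabla-i(\zeta_1,\zeta_2))w\|\ge\bigl\|\nabla|w|\bigr\|\ge c\|w\| .
\]
The left-hand side is also at least $|\zeta|-2k$ at $t_0$. Therefore
\begin{equation}\label{factor}
\|(N-\zeta)w(t_0)\|\ge k^{-2}(1+|\zeta|)\,\|w(t_0)\| .
\end{equation}
Any $Q\neq0$ of degree at most $m$ can be written $Q(N)=a\prod_j(N-\zeta^{(j)})/(1+|\zeta^{(j)}|)$, with $|a|\ge|Q|_1$. Each partial product has $|\cdot|_1\le1$. Applying~\eqref{factor} one factor at a time, we see that~\eqref{large} holds for every such $Q$. Thus the functions $Q(N)v$ form a space of dimension $m+1$, and all its normalized elements satisfy~\eqref{good}. Let $w_0,\dots,w_m$ be a basis of this space that is orthonormal at $t_0$.

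\emph{Step 2: a bound on the dimension.} All times below lie in the middle half of the interval. Let $\varphi\ge0$ be a nonzero smooth radial function supported in the unit disc. For $(z,\xi)\in Y\times S^1$, put
\[
f(t,z,\xi):=\frac1\rho\int\varphi(a/\rho)\,e^{-ik\xi\cdot a}\,w(t,z+a)\,da .
\]
Define $f'$ and $f''$ in the same way, with $\nabla\varphi$ and $\Delta\varphi$ in place of $\varphi$. Then
\begin{equation}\label{transport}
(\nabla-ik\xi)f=-\rho^{-1}f',\qquad 2ik\,(\xi\cdot\nabla-ik)f=(\Delta+k^2)f-\rho^{-2}f'' .
\end{equation}
Let $f_j$ correspond to $w_j$, and put
\[
F:=\sum_j|f_j|^2,\qquad W:=\sum_j\bigl(|f_j|^2+|f_j'|^2+|f_j''|^2\bigr).
\]

By~\eqref{radial}, $\int_{SY}|f|^2=\langle\mu(\sqrt{-\Delta})w,w\rangle$, where
\[
\mu(x):=\rho^2\int_{S^1}\bigl|\hat\varphi\bigl(\rho(xe_1-k\xi)\bigr)\bigr|^2d\xi .
\]
We have $\mu\le C\rho/k$ everywhere, and $\mu(x)\ge c\rho/k$ for $|x-k|\le1/(2\rho)$. For $\rho$ small, this window carries at least half of the spectral mass of $w$, by~\eqref{good}. The upper bound also holds for $f'$ and $f''$. So
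\begin{equation}\label{mass}
c(m+1)\rho/k\le\int_{SY}F\le\int_{SY}W\le C(m+1)\rho/k .
\end{equation}

Next, \eqref{transport} and $k\rho^2\ge1$ give
\[
|f|^2+|(\xi\cdot\nabla-ik)f|^2\le C\int_{\operatorname{dist}(\cdot,z)\le\rho}\bigl(|w|^2+k^{-2}|(\Delta+k^2)w|^2\bigr).
\]
Integrate this along a segment of fixed small length in the direction $\xi$. Any given point is within distance $\rho$ of a part of the segment of length at most $C\rho$. The one-dimensional Sobolev inequality and~\eqref{good} then give $|f|^2\le C\rho$. This holds for every normalized combination $w$ of the $w_j$, so $F\le C\rho$. Hence
\begin{equation}\label{FW}
\int_{SY}FW\le C(m+1)\rho^2/k .
\end{equation}

By~\eqref{transport} and~\eqref{good},
\[
|\nabla F|\le C\rho^{-1}\sqrt{FW},\qquad|\partial_tF+2k\,\xi\cdot\nabla F|\le C\rho^{-2}\sqrt{FW},
\]
the second inequality holding up to an error of norm $O(e^{-H/4})$. Let $\bar F$ be the average of $F$ against a smooth probability density in time. By~\eqref{FW},
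\[
\|\xi\cdot\nabla\bar F\|\,\|\nabla\bar F\|\le\frac C{k\rho^3}\cdot\frac{(m+1)\rho^2}k .
\]
The function $\bar F$ vanishes over $\sigma$. Lemma~\ref{pestov}(ii) and~\eqref{mass} therefore give $m+1\le C\cA\rho^{-3}$.
\end{proof}

When $P$ is rational, $Y$ is compact and Proposition~\ref{dim} applies to $\tilde u$. In general we first extract from $\tilde u$ a solution with compact support.

\begin{prop}\label{local}
Consider case (a) or (c). Let $n:=\lceil C_0R^{-4}\rceil$ with $C_0$ large, and let $L:=\max(1,1/\sep(n))$. There is a solution $v$ satisfying the assumptions of Proposition~\ref{dim} with
\[
\rho=cR,\qquad\cA\le Cn,\qquad H=ckR^2/L^2 .
\]
\end{prop}

\begin{proof}
The restrictions on $s$ ensure that these parameters lie in the required ranges and that $L=o(k)$.

For a path in $Y$ that starts at $z$ and avoids the vertices, let $(x,y)$ be the components of the displacement from $z$ along $\xi$ and across $\xi$. Define
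\[
D(z,\xi):=\inf\max\Bigl(\frac{\text{length}}L,\ \frac{4\max|y|}R\Bigr),
\]
where the infimum is over such paths ending on $\sigma$. This is a function on $SX$ that vanishes over~$\sigma$. Adding a segment at the start of a path shows that $|\xi\cdot\nabla D|\le1/L$ and $|\nabla D|\le4/R$. Rotating $\xi$ shows that $\min(D,1)$ is $(4L/R)$-Lipschitz in $\xi$. Lemma~\ref{pestov}(ii), applied to $F=\min(D,1)^2$, gives $(\int F)^2\le C(RL)^{-1}\int F$. Hence
\begin{equation}\label{vol}
\operatorname{vol}\{D>\tfrac14\}\le C/(RL)\qquad\text{in }SX .
\end{equation}

We claim that, for fixed $\xi$, each connected component of the set of regular points of $Y$ where $D(\cdot,\xi)>\frac12$ meets fewer than $n$ tiles. Otherwise it meets $n$ tiles that are connected through their sides. At least half of them have the same orientation, and for these the directions $g^{-1}\xi$ in $P$ are $1/L$-separated. Each of them yields a subset of $\{D>\frac14\}$ with base area $cR^2$ and angular size $cR/L$. These subsets of $SX$ are disjoint. So~\eqref{vol} gives $n\le CR^{-4}$, with $C$ independent of $C_0$ and $L$. This is false for $C_0$ large.

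Let $\chi$ be a radial cutoff supported in the unit disc and equal to $1$ on the disc of radius $\frac12$. Put
\[
f(t,z,\xi):=\int\chi(a/R)\,\overline{\phi_{0,\xi}(a)}\,\tilde u(t,z+a)\,da .
\]
For fixed $\xi\in S^1$, this is an $R/2$-transparent solution on $Y$, of accuracy $c'K$ on $J$. We claim that
\begin{equation}\label{small}
|\partial_z^\alpha f(t,z,\xi)|\le k^{C(1+|\alpha|)}e^{-H}\qquad\text{if }D(z,\xi)<1,\quad|t-t_0|\le T/8,\quad|\alpha|\le k .
\end{equation}
Take a path from $z$ to $\sigma$ with length at most $L$ and $|y|\le R/4$. Let $\gamma(l)=(x(l),y(l))$ be its development in the plane, parametrized by arclength. By transparency, $\tilde u$ defines functions $\tilde u_l$ on the plane discs $|a-\gamma(l)|\le R$, and these agree on overlaps for nearby $l$. The Gaussian $\Phi_x=e^{ix\Delta/(2k)}\phi_{0,\xi}$ satisfies
\[
|\Phi_x(a)|\le\exp\Bigl(-\frac{k|a-(x,0)|^2}{1+4x^2}\Bigr).
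\]
Consider
\[
I(l):=\int\chi\Bigl(\frac{a-\gamma(l)}R\Bigr)\,\overline{\Phi_{x(l)}(a)}\ \partial^\alpha\tilde u_l\Bigl(t+\frac{x(l)}{2k},a\Bigr)\,da .
\]
After an integration by parts, every term of $I'(l)$ contains either $\partial^\alpha(i\partial_t+\Delta)\tilde u$ or a derivative of the cutoff. On the support of the latter, $|a-(x(l),0)|\ge R/4$. So $|I'|\le k^{C(1+|\alpha|)}e^{-H}$. At the start of the path $I=\partial_z^\alpha f$. At the end $I=0$, since $\tilde u$ vanishes near $\sigma$. This proves~\eqref{small}.

The integral of $f$ over $\xi\in S^1$ is the convolution of $\tilde u$ with a radial kernel. The Fourier transform of this kernel is bounded, and it is at least $ck^{-3/2}$ on $[k-1,k+1]$. By~\eqref{radial} on $X$, there is $(z_0,\xi)$ with $|f(t_0,z_0,\xi)|\ge ck^{-3/2}$. Then $D(z_0,\xi)\ge1$, by~\eqref{small}.

Fix this $\xi$ and take the component of $\{D(\cdot,\xi)>\frac12\}$ that contains $z_0$. Add to it those discs of radius $R/100$ around vertices of $Y$ that it meets. Convolve the indicator function of the resulting set with a Gevrey mollifier of radius $R/400$, and call the result $\eta$. The function $\eta$ equals $1$ near $z_0$, and it is constant within distance $R/200$ of each vertex of $Y$. Wherever it is not locally constant, $D<1$. Since $f$ vanishes near the removed vertices, $v:=\eta f$ is $cR$-transparent, and the $cR$-neighbourhood of its support lies in a compact set of area at most $Cn$. By~\eqref{small}, $v$ has accuracy $H$. Finally, the value of $v(t_0)$ at $z_0$ and the bound on its gradient give $\|v(t_0)\|\ge k^{-C}$.
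\end{proof}

\section{Controllability of the Schrödinger equation}\label{sec:control}

\begin{thm}\label{main}
Let $P$ be a polygon, let $\omega\subset P$ or $\Gamma\subset\partial P$ be nonempty and open, and let $T>0$. Assume one of the following:
\begin{enumerate}[(a)]
\item $s=1$;
\item $P$ is rational and $1\le s<\frac43$;
\item $P$ is Diophantine of exponent $\tau$, its vertices are illuminated, and $1\le s<1+\frac1{8+8\tau}$.
\end{enumerate}
Then for all $\psi_0,\psi_1\in\cG^s$ there is a square integrable control $h$ that steers~\eqref{int}, respectively~\eqref{bdy}, from $\psi(0)=\psi_0$ to $\psi(T)=\psi_1$. Moreover, for every $\varepsilon>0$ there is $C$ such that every finite sum $u_0$ of eigenfunctions satisfies
\begin{equation}\label{obs}
\bigl\|\exp(-\varepsilon A^{1/(2s)})u_0\bigr\|\le C\,O_T(u_0).
\end{equation}
\end{thm}

\begin{rem}
By~\eqref{obs}, the normalized eigenfunctions of any polygon satisfy $\|e_\lambda\|_{L^2(\omega)}\ge c_\varepsilon e^{-\varepsilon\sqrt\lambda}$ for every $\varepsilon>0$. Those of a rational polygon satisfy $\|e_\lambda\|_{L^2(\omega)}\ge c_\varepsilon\exp(-\lambda^{3/8+\varepsilon})$. In the disc, by contrast, the whispering gallery modes are $O(e^{-c\sqrt\lambda})$ on any $\omega$ with closure in the interior. A null controllable state satisfies $|\langle\psi_0,e_\lambda\rangle|\le C\|e_\lambda\|_{L^2(\omega)}$, so even statement (a) fails there.

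We do not claim that the orders in (b) and (c) are optimal. We do not know whether some $s>1$ is admissible in every polygon.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{main}]
We first show that no sequence satisfies~\eqref{hyp}. In case (b), Proposition~\ref{dim} applied to $\tilde u$ gives $k^{1/s}\le Ck^{3-3/s}\log k$, which is false for $s<\frac43$. In the other two cases, Propositions~\ref{dim} and~\ref{local} give
\[
k\le CL^2R^{-9}\log k .
\]
In case (a) this is false because $R$ and $L$ do not depend on $k$. In case (c) it is false because $L\le CR^{-4\tau}$, $R=ck^{1/s-1}$ and $(9+8\tau)(1-1/s)<1$. Since $T$ is arbitrary, it follows that for $k$ large
\begin{equation}\label{window}
\|u_0\|\le e^{\varepsilon K/2}\,O_{T/2}(u_0)\qquad\text{whenever }u_0=\mathbf 1_{[k^2-k,\,k^2+k]}(A)u_0 .
\end{equation}

We now assemble the spectral windows. If $\varphi$ is supported in $[0,T/2]$, then
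\begin{equation}\label{mult}
O_{T/2}(\hat\varphi(A)u_0)\le\|\varphi\|_{L^1}\,O_T(u_0).
\end{equation}
Let $\varphi_0$ be a probability density of Gevrey order $2$ supported in $[0,T/4]$. For an eigenvalue $\lambda=k^2$, convolve $\varphi_0$ with $\lfloor Tk/16\rfloor$ copies of the uniform density on $[0,4/k]$, multiply by $e^{i\lambda t}$, and call the result $\varphi_\lambda$. There is $c_0>0$ such that
\[
\hat\varphi_\lambda(\lambda)=1,\qquad|\hat\varphi_\lambda(\lambda')|\le Ce^{-2c_0(k+\sqrt{\lambda'})}\quad\text{for }\lambda'>0,\ |\lambda'-\lambda|>k .
\]
We may assume $\varepsilon\le c_0$. Denote the left-hand side of~\eqref{obs} by $\|u_0\|_*$, and let $\Pi_\lambda$ be the eigenprojector. Apply~\eqref{window} to the part of $\hat\varphi_\lambda(A)u_0$ that lies in the window. For large $\lambda$ this gives
\begin{equation}\label{proj}
\|\Pi_\lambda u_0\|_*\le e^{-\varepsilon K/2}\,O_{T/2}(\hat\varphi_\lambda(A)u_0)+Ce^{-c_0k}\|u_0\|_* .
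\end{equation}

By Weyl's law we can choose $\lambda_*$ so that~\eqref{proj} holds for $\lambda\ge\lambda_*$, and so that the sum of $Ce^{-c_0k}$ over these eigenvalues is at most $\frac12$. Let $Q$ be the monic polynomial whose roots are the distinct eigenvalues below $\lambda_*$. By~\eqref{mult}, applied to derivatives of $\varphi_\lambda$,
\[
O_{T/2}(\hat\varphi_\lambda(A)Q(A)u_0)\le C\lambda^{\deg Q}\,O_T(u_0).
\]
Applying~\eqref{proj} to $Q(A)u_0$ and summing over $\lambda\ge\lambda_*$, we obtain $\|Q(A)u_0\|_*\le C\,O_T(u_0)$. This controls the eigenvalues $\lambda\ge\lambda_*$.

For an eigenvalue $\lambda<\lambda_*$, let $Q_\lambda(x):=Q(x)/(x-\lambda)$. The function $Q_\lambda(A)\hat\varphi_\lambda(A)u_0$ is the sum of $Q_\lambda(\lambda)\Pi_\lambda u_0$ and a term whose observation is at most $C\|Q(A)u_0\|_*$. So~\eqref{mult} gives $\|\cC\Pi_\lambda u_0\|\le C\,O_T(u_0)$. Eigenfunctions are analytic on $X$ away from the vertices, hence $\cC$ is injective on each eigenspace. This proves~\eqref{obs}.

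Finally, let $\psi_0\in\cG^s$. For $\varepsilon$ small, \eqref{obs} gives $|\langle\psi_0,u_0\rangle|\le C\,O_T(u_0)$. By the Riesz representation theorem there is $h\in L^2$ such that
\[
\langle\psi_0,u_0\rangle=i\int_0^T\langle h(t),\cC e^{-itA}u_0\rangle\,dt
\]
for all finite sums $u_0$ of eigenfunctions. This identity says that the solution with initial state $\psi_0$ and control $h$ vanishes at time $T$. Applying the result to $\psi_0-e^{iTA}\psi_1\in\cG^s$ gives a control that steers $\psi_0$ to $\psi_1$.
\end{proof}

\end{document}
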